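\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\GP}{\mathrm{GP}}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp Hall-type theorems]{Sharp Hall-type theorems for clique-free transversals and general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove two sharp Hall-type theorems in which the condition on the representatives is not pairwise. First, if the vertices of a graph of maximum degree $\Delta$ are partitioned into classes of size at least $s\Delta/(s-1)^2$, then some transversal contains no clique of size $s$. This proves a conjecture of Szab\'o and Tardos; the case $s=2$ is Haxell's theorem. Second, we give a best possible form of the geometric Hall-type theorem of Holmsen, Mart\'inez-Sandoval and Montejano. Both results follow from one vanishing criterion for the real homology of an arbitrary simplicial complex.
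\end{abstract}

\section{Introduction}

\subsection{Background}
Let $V_1,\dots,V_m$ be finite sets, and for $I\subset[m]=\{1,\dots,m\}$ write $V_I=\bigcup_{i\in I}V_i$. By Hall's theorem \cite{hall}, we can choose distinct elements $v_i\in V_i$ whenever $|V_I|\geq |I|$ for all $I$. Aharoni and Haxell \cite{AH} found a topological method for choosing representatives under stronger requirements, which was developed further in \cite{meshulam}, \cite{ABM} and \cite{KM}. For requirements on \emph{pairs} of representatives the method gives sharp results. One of them is Haxell's theorem \cite{haxell}: if the vertices of a graph of maximum degree $\Delta\geq1$ are partitioned into classes of size at least $2\Delta$, then there is an independent \emph{transversal}, that is, an independent set with exactly one vertex in each class. We consider two problems in which the forbidden sets are larger than pairs.

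The first concerns cliques. Let $p(\Delta,s)$ be the least positive integer such that every graph of maximum degree at most $\Delta$, partitioned into classes of at least this size, has a transversal containing no $K_s$. Szab\'o and Tardos \cite{ST} proved that
\[p(\Delta,s)\geq \frac{s}{(s-1)^2}\,\Delta\]
when $s-1$ divides $\Delta$, and conjectured that their construction is optimal (see also \cite{LS}). Haxell's theorem confirms this for $s=2$, and it implies $p(\Delta,s)\leq 2\lfloor \Delta/(s-1)\rfloor$ for $\Delta\geq s-1$ \cite{LS}. For triangles these bounds are $3\Delta/4$ and $\Delta$. Harris and Srinivasan \cite{HS} showed that the coefficient of $\Delta$ is asymptotic to $1/s$ as $s\to\infty$. To our knowledge it had not been determined for any $s\geq3$.

The second problem is geometric. A set in $\R^d$ is in \emph{general position} if it has no affinely dependent subset with at most $d+1$ points. Let $\varphi(X)$ be the largest size of a subset of $X$ in general position. A \emph{system of general position representatives} for finite sets $X_1,\dots,X_m\subset\R^d$ consists of $m$ distinct points $x_i\in X_i$ in general position. Call $f\colon\mathbb N\to\mathbb N$ \emph{admissible} in $\R^d$ if such a system exists whenever $\varphi(X_I)\geq f(|I|)$ for every non-empty $I$. Holmsen, Mart\'inez-Sandoval and Montejano \cite{HMM} proved that one may take $f(k)=k$ for $k\leq d+1$ and $f(k)=d\binom{2k-2}{d}+1$ for larger $k$, and they asked for better bounds. Lew \cite{lew} lowered the second expression to $d\sum_{r=1}^d r\binom{k-1}{r}+1$.

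\subsection{Our results}
We prove the conjecture of Szab\'o and Tardos, in the following Hall-type form.

\begin{theorem}\label{clique}
Let $s\geq2$ and $\Delta\geq1$ be integers. Let $G$ be a graph of maximum degree at most $\Delta$ with vertex partition $V_1\cup\dots\cup V_m$. If
\[|V_I|>\frac{s\Delta}{(s-1)^2}\,(|I|-1)\]
for every non-empty $I\subset[m]$, then $G$ has a transversal containing no $K_s$.
\end{theorem}

Together with the lower bound, which we reprove in Proposition \ref{cliquelower}, this gives
\[p(\Delta,s)=\left\lceil \frac{s\Delta}{(s-1)^2}\right\rceil\qquad\text{whenever $s-1$ divides $\Delta$.}\]
For all other $\Delta$, the value of $p(\Delta,s)$ is this number or one less.

For the geometric problem, let
\[A_d(k)\coloneqq\begin{cases}k&\text{if }k\leq d+1,\\ d\binom{k-1}{d}+1&\text{if }k>d+1.\end{cases}\]
This strictly increasing function appears in \cite[Lemma 2.1]{HMM} as the cost of a single greedy step: a set of $k-1$ points in general position can be extended by a point of any set $X$ with $\varphi(X)\geq A_d(k)$. It turns out that nothing more is needed for the whole Hall-type theorem.

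\begin{theorem}\label{geometric}
Let $X_1,\dots,X_m$ be finite sets in $\R^d$. If
\[\varphi(X_I)\geq A_d(|I|)\]
for every non-empty $I\subset[m]$, then there is a system of general position representatives.
\end{theorem}

Theorem \ref{geometric} becomes false if any one value of $A_d$ is lowered by $1$ (Proposition \ref{minimal}). This leaves room for admissible functions which are larger than $A_d$ at small arguments and grow more slowly later. We do not determine the slowest possible growth, but we show that its exponent is linear in the dimension.

\begin{theorem}\label{growth}
If $f$ is non-decreasing and admissible in $\R^d$, then $f(k)\geq k^{d/8}$ for all sufficiently large $k$.
\end{theorem}

It was also asked in \cite{HMM} how large $\varphi(X)$ must be to make the complex of general position subsets of $X$ highly connected. We find the exact answer for real homology in every dimension, and for homotopy groups in the plane (Theorems \ref{gpacyclic} and \ref{homotopy}).

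\subsection{Outline of paper}
Section \ref{lower} contains the lower bounds, which are elementary. In Section \ref{upper} we state our connectivity theorems and deduce Theorems \ref{clique} and \ref{geometric}. The connectivity theorems are proved in Section \ref{proofs}, and Section \ref{remarks} discusses matroids and open problems.

We use basic simplicial homology. Every complex contains the empty face. A complex $K$ is \emph{$k$-acyclic} if $\tilde H_i(K;\R)=0$ for $-1\leq i\leq k$. In particular, a complex is $(-1)$-acyclic if it has a vertex.

The main step is Lemma \ref{cover}. As in the work of Aharoni, Berger and Meshulam \cite{ABM} and of Lew \cite{lew}, we represent a homology class by a harmonic cycle, an idea due to Eckmann \cite{eckmann}. Those papers go on to compare Laplacians in consecutive dimensions. We take the coboundary of the harmonic cycle in the full simplex, which is supported on non-faces, and split it according to the reasons why these sets are forbidden. The pieces are indexed by vertex neighborhoods in the first problem and by hyperplanes in the second.

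\section{Lower bounds by elementary constructions}\label{lower}

\subsection{Cliques}
The following is essentially the bound of Szab\'o and Tardos \cite{ST}. We include a proof by the method of Haxell and Wdowinski \cite{HW}. Notice that $p(\Delta,s)=1$ when $\Delta<s-1$.

\begin{prop}\label{cliquelower}
If $\Delta\geq s-1$ and $n=\lfloor s\Delta/(s-1)\rfloor$, then $p(\Delta,s)\geq\lceil n/(s-1)\rceil$.
\end{prop}

\begin{proof}
Put $a=\lfloor\Delta/(s-1)\rfloor$ and $t=\lceil n/(s-1)\rceil-1$, so that $(s-1)t\leq n-1$. Let $H$ be the complete $s$-partite graph on $n=\Delta+a$ vertices with parts of size $a$ or $a+1$. At least one part has size $a$, and the maximum degree is $\Delta$. Start with one copy of $H$, using its parts as classes. Every class has size at least $a$, and every transversal contains $K_s$. We will keep both properties.

Suppose some class $U$ has size less than $t$; then $t\geq a+1$. Add a disjoint copy of $H$, whose parts become new classes, and distribute the vertices of $U$ among these classes as follows. Set aside one part of size $a$ and bring the others to size $t$. This takes $(s-1)t-(n-a)\leq a-1$ vertices. The rest of $U$ goes to the last part, whose size becomes $n+|U|-(s-1)t>|U|$.

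A transversal of the new partition which avoids $U$ contains a $K_s$ in the new copy of $H$. One which meets $U$ contains a transversal of the old partition, and hence a $K_s$. The total amount by which the classes fall short of size $t$ has decreased, so after finitely many steps all classes have size at least $t$.
\end{proof}

\subsection{General position}
Given distinct hyperplanes $H_1,\dots,H_N$ in $\R^d$, we can choose $d$ points on each so that all $dN$ points are distinct and in general position. Indeed, choose the points one at a time, with each point for $H_i$ avoiding the other hyperplanes and the affine hulls of all sets of at most $d$ earlier points. None of these hulls contains $H_i$, since fewer than $d$ earlier points lie on $H_i$.

It follows that for every set $S$ of $k-1$ points in general position there is a set $T(S)$ of $A_d(k)-1$ points in general position, none of which extends $S$ to a larger set in general position. For $k\leq d+1$ take $T(S)=S$, and otherwise use the hyperplanes spanned by $S$. Similar configurations, with one point on each hyperplane, appear in \cite[Section 1.2]{HMM} and \cite[Example 5.2]{KK}.

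\begin{prop}\label{minimal}
For every $m$ there are finite sets $X_1,\dots,X_m\subset\R^d$ with no system of general position representatives, such that $\varphi(X_{[m]})\geq A_d(m)-1$ and $\varphi(X_I)\geq A_d(|I|)$ for every non-empty proper subset $I\subset[m]$.
\end{prop}

\begin{proof}
We choose points $p_1,\dots,p_{m-1}$ in turn, writing $T_j=T(\{p_1,\dots,p_{j-1}\})$. Take $p_j$ generic, so that it extends both $\{p_1,\dots,p_{j-1}\}$ and $T_j$ to larger sets in general position. Put $X_j=T_j\cup\{p_j\}$ for $j<m$, and $X_m=T_m$. By induction the representative of $X_j$ must be $p_j$ for every $j<m$, and then $X_m$ cannot be represented.

If $j=\max I<m$, then $\varphi(X_I)\geq|X_j|=A_d(j)\geq A_d(|I|)$. If $m\in I$, then $\varphi(X_I)\geq A_d(m)-1$, which is at least $A_d(|I|)$ unless $I=[m]$.
\end{proof}

The next construction starts from a projected random subset of a grid, a device used for general position problems by Balogh and Solymosi \cite{BS}.

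\begin{proof}[Proof of Theorem \ref{growth}]
Taking $k$ copies of a set of $k-1$ points in general position shows that $f(k)\geq k$, so we may assume $d>8$. Choose an integer $h$ with $|h-(d+2)/4|\leq1/2$, and put
\[r=2h-1,\qquad \ell=d-r\geq1,\qquad D=8hd,\qquad \beta=1-\frac{r-1}{d}-\frac dD.\]
Since $h(d+2-2h)\geq d(d+4)/8$, we have $h\beta\geq(d+3)/8$.

Let $q$ be large and consider the grid $[q]^D$, which has $n=q^D$ points. A flat of dimension at most $r-1$ contains at most $q^{r-1}$ of them. Hence at most $n^rq^{d^2}$ subsets of size $d+1$ lie in such a flat. Keep each grid point independently with probability $\pi=\frac12n^{-(r-1)/d}q^{-d}$. The expected number of these subsets that survive is at most $\pi n/2$. Deleting a point from each and projecting generically to $\R^r$, we obtain points $x_1,\dots,x_N$, where $N\geq\pi n/2=n^\beta/4$, any $d+1$ of which affinely span $\R^r$.

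Let $m=\Theta(n^{1/h})$ be the least integer with $\binom mh>(hq)^D$. Among any $m$ grid points, two different $h$-subsets have the same sum. Thus any $m$ of the $x_i$ include an affinely dependent set of size at most $2h=r+1$.

Now put $\hat x_i=(1,x_i,z_i)\in\R^{d+1}$, where the $z_i\in\R^\ell$ are generic, and let $W=\{0\}\times\R^\ell$. Any $d+1$ of these vectors are linearly independent, while any $m$ of them include at most $r+1$ which are linearly dependent modulo $W$.

Identify a point $y\in\R^d$ with the line spanned by $(1,y)$. Fix a set $Y\subset\R^d$ of $f(\ell)\geq\ell$ points in general position. Every $\ell$-subset $Z\subset Y$ spans an $\ell$-dimensional subspace $W_Z\subset\R^{d+1}$. Among the linear maps of $\R^{d+1}$ which send $W$ into $W_Z$, a generic one is invertible and gives every $\hat x_i$ a non-zero first coordinate. The images of the $\hat x_i$ therefore define a set $X_Z\subset\R^d$ of $N$ points in general position.

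Take $\ell$ copies of $Y$ and $m$ copies of every $X_Z$. In a system of general position representatives, the copies of $Y$ would be represented by some $\ell$-set $Z$. At most $r+1$ of the representatives of the copies of $X_Z$ would then form, together with $Z$, an affinely dependent set of size at most $d+1$. So there is no such system, and some subfamily violates the condition given by $f$. It cannot consist of copies of $Y$ only. Therefore
\[f\left(\ell+\binom{|Y|}{\ell}m\right)>N.\]
Given a large $k$, choose the largest $q$ for which the argument of $f$ is at most $k$. Since $Y$ is fixed, $m=\Theta(k)$, and $f(k)>N=\Omega(k^{h\beta})$.
\end{proof}

\section{Sharp upper bounds by topological methods}\label{upper}

\subsection{The two complexes}
For a graph $G$, let $F_s(G)$ be the complex of vertex sets which contain no $K_s$. For $s=2$ this is the independence complex of $G$.

\begin{theorem}\label{cliqueacyclic}
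Let $s\geq2$ and $k\geq-1$. If $G$ has maximum degree at most $\Delta$ and more than $(k+1)s\Delta/(s-1)^2$ vertices, then $F_s(G)$ is $k$-acyclic.
\end{theorem}

For a finite multiset $X\subset\R^d$, let $\GP(X)$ be the complex of subsets in general position, introduced in \cite{HMM}. Two copies of a point are different vertices, and they form an affinely dependent set.

\begin{theorem}\label{gpacyclic}
Let $d\geq1$ and $k\geq-1$. If $\varphi(X)\geq A_d(k+2)$, then $\GP(X)$ is $k$-acyclic.
\end{theorem}

\begin{remark}\label{sharp}
This bound is exact for all $d$ and $k$. For $k=-1$ take $X=\emptyset$. For $k\geq 0$, let $S$ be a set of $k+1$ points in general position, and let $X$ consist of $T(S)$ and two copies of $S$. Then $\varphi(X)\geq A_d(k+2)-1$. The two copies of $S$ induce the boundary of a cross-polytope, a $k$-sphere whose facets are maximal faces of $\GP(X)$. Its fundamental cycle is therefore not a boundary.
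\end{remark}

Following \cite{HMM}, let $g_d(k)$ be the least integer such that $\varphi(X)\geq g_d(k)$ implies that $\GP(X)$ is $k$-connected. It is shown there that $g_d(k)=k+2$ for $k<d$ and $g_d(k)\leq d\binom{2k+2}{d}+1$ otherwise, and the value $g_2(2)=7$ is recorded. Kim and Kim \cite{KK} proved that $g_d(k)=\Theta(k^d)$. The next result is not needed for the Hall-type theorems.

\begin{theorem}\label{homotopy}
For $k\geq d\geq2$ we have
\[d\binom{k+1}{d}+1\;\leq\; g_d(k)\;\leq\;\left\lfloor\frac{(d+1)^2}{4}\right\rfloor\binom{k+1}{d}+1.\]
In particular, $g_2(k)=k^2+k+1$.
\end{theorem}

\subsection{Colorful simplices}
If the vertices of a complex $K$ are partitioned into $V_1,\dots,V_m$, a face is \emph{colorful} if it has exactly one vertex in each class. We write $K[U]$ for the subcomplex induced on $U$. We use the homological form of the criterion of Aharoni and Haxell; see \cite{meshulam} and \cite[Proposition 3.1]{KM}.

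\begin{prop}[Meshulam]\label{colorful}
If $K[V_I]$ is $(|I|-2)$-acyclic for every non-empty $I\subset[m]$, then $K$ has a colorful face.
\end{prop}

\begin{proof}[Proof of Theorem \ref{clique}]
We have $F_s(G)[V_I]=F_s(G[V_I])$, and this complex is $(|I|-2)$-acyclic by Theorem \ref{cliqueacyclic}. Proposition \ref{colorful} gives a colorful face of $F_s(G)$, which is the required transversal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
Let $X$ be the disjoint union of the $X_i$, viewed as a multiset. Repeating points does not change $\varphi$. By Theorem \ref{gpacyclic}, the subcomplex of $\GP(X)$ induced on the classes indexed by $I$ is $(|I|-2)$-acyclic. Proposition \ref{colorful} gives a colorful face, which is a system of general position representatives.
\end{proof}

\section{Proofs of Theorems \ref{cliqueacyclic}, \ref{gpacyclic} and \ref{homotopy}}\label{proofs}

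\subsection{Weighted boundary operators}
Let $V$ be a finite ordered set with weights $w(v)>0$, and write $w(U)=\sum_{v\in U}w(v)$. Give the exterior algebra of $\R^V$ the inner product in which the usual monomials $e_\sigma$, $\sigma\subset V$, are orthonormal. The coefficient of $e_\sigma$ in an element $f$ is denoted by $f(\sigma)$. We abbreviate $\sigma\cup\{v\}$ and $\sigma\setminus\{v\}$ to $\sigma+v$ and $\sigma-v$.

For $U\subset V$, let $\delta_U$ be left multiplication by $\sum_{v\in U}\sqrt{w(v)}\,e_v$, and let $\partial_U$ be its adjoint. Explicitly,
\begin{equation}\label{boundary}
(\partial_Ug)(\sigma)=\sum_{v\in U\setminus\sigma}\epsilon(v,\sigma)\sqrt{w(v)}\,g(\sigma+v),
\end{equation}
where the sign is defined by $e_v\wedge e_\sigma=\epsilon(v,\sigma)e_{\sigma+v}$. The standard identity for exterior multiplication and contraction reads
\begin{equation}\label{clifford}
\partial_U\delta_U+\delta_U\partial_U=w(U)\,\mathrm{id}.
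\end{equation}
It gives $\|\delta_Ug\|^2+\|\partial_Ug\|^2=w(U)\|g\|^2$, and so
\begin{equation}\label{norm}
\|\partial_Ug\|^2\leq w(U)\|g\|^2 .
\end{equation}
Notice that this bound does not depend on the degree of $g$.

For a complex $K$ on $V$, let $E_u(K)$ be the span of the $e_\sigma$ with $\sigma\in K$ and $|\sigma|=u$. These spaces form a chain complex under $\partial_V$. In the basis $e_\sigma/\prod_{v\in\sigma}\sqrt{w(v)}$ it is the usual augmented chain complex of $K$, so its homology at $E_u(K)$ is $\tilde H_{u-1}(K;\R)$.

\subsection{A vanishing criterion}
Fix an integer $u\geq0$. A set $\tau\subset V$ of size $u+1$ is \emph{critical} if $\tau\notin K$ but $\tau-v\in K$ for some $v\in\tau$.

\begin{lemma}\label{cover}
Let $K$ be a complex on $V$, let $w\colon V\to[0,\infty)$, and let $\{U_j\}_{j\in J}$ be a finite family of subsets of $V$. Let $A,B\geq0$. Suppose that every critical set $\tau$ is assigned real numbers $\alpha_j(\tau)$, $j\in J$, so that the following hold.
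\begin{enumerate}[\upshape(i)]
\item If $\tau$ is critical and $\tau-v\in K$, then $\sum_{j:\,v\in U_j}\alpha_j(\tau)=1$.
\item If $\tau$ is critical, then $\sum_{j}\alpha_j(\tau)^2\,w(U_j)\leq B$.
\item For every face $\sigma$ of size $u$, there are at most $A$ indices $j$ for which some $v\in U_j$ makes $\sigma+v$ critical with $\alpha_j(\sigma+v)\neq0$.
\end{enumerate}
If $w(V)>AB$, then $\tilde H_{u-1}(K;\R)=0$.
\end{lemma}

\begin{proof}
Since the inequality $w(V)>AB$ is strict, we may increase $w$ and $B$ slightly and assume that all weights are positive.

Suppose the homology group is non-zero. Then there is a non-zero $f\in E_u(K)$ which satisfies $\partial_Vf=0$ and is orthogonal to $\partial_VE_{u+1}(K)$. Put $g=\delta_Vf$, computed in the whole exterior algebra. For a face $\tau$ of size $u+1$ we have $g(\tau)=\langle f,\partial_Ve_\tau\rangle=0$. Hence $g$ is supported on critical sets. By \eqref{clifford} we have $\partial_Vg=w(V)f$, and therefore $\|g\|^2=\langle f,\partial_Vg\rangle=w(V)\|f\|^2$. It follows that $g\neq0$, that $\partial_Vg$ is supported on faces of size $u$, and that
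\begin{equation}\label{eigen}
\|\partial_Vg\|^2=w(V)\|g\|^2 .
\end{equation}

For $j\in J$ define
\[g_j\coloneqq\sum_{\tau\text{ critical}}\alpha_j(\tau)\,g(\tau)\,e_\tau .\]
Let $\sigma$ be a face of size $u$. By \eqref{boundary} and (i),
\begin{align*}
\sum_j(\partial_{U_j}g_j)(\sigma)
&=\sum_{v:\,\sigma+v\text{ critical}}\epsilon(v,\sigma)\sqrt{w(v)}\,g(\sigma+v)\sum_{j:\,v\in U_j}\alpha_j(\sigma+v)\\
&=(\partial_Vg)(\sigma).
\end{align*}
By (iii), at most $A$ terms on the left are non-zero. The Cauchy--Schwarz inequality gives
\[(\partial_Vg)(\sigma)^2\leq A\sum_j(\partial_{U_j}g_j)(\sigma)^2 .\]
Summing over the faces of size $u$, and then using \eqref{norm} and (ii), we obtain
\begin{align*}
\|\partial_Vg\|^2&\leq A\sum_j\|\partial_{U_j}g_j\|^2\leq A\sum_jw(U_j)\|g_j\|^2\\
&=A\sum_{\tau\text{ critical}} g(\tau)^2\sum_j\alpha_j(\tau)^2w(U_j)\leq AB\|g\|^2 .
\end{align*}
With \eqref{eigen} this gives $w(V)\leq AB$, a contradiction.
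\end{proof}

\begin{proof}[Proof of Theorem \ref{cliqueacyclic}]
Let $V$ be the vertex set of $G$ and fix $0\leq u\leq k+1$. We apply Lemma \ref{cover} to $K=F_s(G)$, with all weights equal to $1$. Take $J=V$, and let $U_a$ be the set of neighbors of the vertex $a$. In every critical set $\tau$ choose a clique $C(\tau)$ of size $s$, and put
\[\alpha_a(\tau)\coloneqq\begin{cases}1/(s-1)&\text{if }a\in C(\tau),\\0&\text{otherwise.}\end{cases}\]
If $\tau-v\in K$, then $v\in C(\tau)$. So $v$ has exactly $s-1$ neighbors in $C(\tau)$, which gives (i). Since $|U_a|\leq\Delta$, condition (ii) holds with $B=s\Delta/(s-1)^2$. Finally, if $v\in U_a$ and $\alpha_a(\sigma+v)\neq0$, then $a\neq v$ and $a\in\sigma+v$, so $a\in\sigma$. Thus (iii) holds with $A=u$. As $|V|>(k+1)B\geq AB$, we conclude that $\tilde H_{u-1}(K;\R)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gpacyclic}]
Let $K=\GP(X)$. Since $X$ is non-empty, it suffices to show that $\tilde H_{u-1}(K;\R)=0$ for $1\leq u\leq k+1$. Put $r=\min\{u,d\}$. Let $T\subset X$ be a set of $\varphi(X)$ points in general position, and let $w$ be its indicator function. Let $J$ be the set of $(r-1)$-dimensional flats spanned by points of $X$, and for $L\in J$ let $U_L$ consist of the elements of $X$ lying in $L$. Then $w(U_L)\leq r$.

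Every critical set $\tau$ contains a minimal affinely dependent set $C$ with $|C|\leq r+1$. Choose one, choose a set $C'$ of size $r+1$ with $C\subset C'\subset\tau$, and put $L(\tau)=\aff C'$. Suppose $\tau-v\in K$. Then $v\in C$, so $v\in\aff(C-v)$ by minimality. Moreover $C'-v$ is affinely independent. Hence $L(\tau)=\aff(C'-v)$ belongs to $J$, contains $v$, and is spanned by $r$ points of $\tau-v$.

Set $\alpha_L(\tau)=1$ for $L=L(\tau)$ and $\alpha_L(\tau)=0$ otherwise. We have just verified (i), as well as (ii) with $B=r$ and (iii) with $A=\binom ur$. Since
\[AB=r\binom ur=A_d(u+1)-1<A_d(k+2)\leq w(X),\]
Lemma \ref{cover} applies.
\end{proof}

\subsection{Arbitrary coefficients}
Lemma \ref{cover} gives no information on torsion. For Theorem \ref{homotopy} we replace the harmonic cycle by a cocycle of minimal support and average over cones. This is how Meshulam and Wallach \cite{MW} and Gromov \cite{gromov} bound the coboundary expansion of a simplex.

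\begin{proof}[Proof of Theorem \ref{homotopy}]
The lower bound is Remark \ref{sharp}. Put $c=\lfloor(d+1)^2/4\rfloor$ and $K=\GP(X)$, and let $T\subset X$ be in general position with $|T|>c\binom{k+1}d$. The $d$-skeleton of $K$ is the independence complex of a matroid of rank $d+1$, which is $(d-1)$-connected \cite{bjorner}. So $K$ is $(d-1)$-connected, and in particular simply connected. By the Hurewicz and universal coefficient theorems, it suffices to show that $\tilde H^{u-1}(K;\mathbb F)=0$ for every field $\mathbb F$ and $d+1\leq u\leq k+1$. We regard cochains as alternating functions on ordered faces, with the usual coboundary $\delta$.

Suppose there is a non-zero class. For a cocycle $f$ representing it, let $N_i$ be the number of faces in $\supp f$ with exactly $i$ vertices outside $T$. Choose $f$ so that $(N_0,N_1,\dots)$ is lexicographically least. Let $j$ be the first index with $N_j>0$, and let $\rho$ be the part outside $T$ of a face counted by $N_j$. Fix an order on $\rho$. Put $t=u-j$, and define
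\[L\coloneqq\{S\subset T:\rho\cup S\in K\},\qquad h(S)\coloneqq f(\rho,S)\quad\text{for }S\in L,\ |S|=t .\]
Then $h\neq0$. It is a cocycle of $L$, since $f$ vanishes on faces with fewer than $j$ vertices outside $T$.

We claim that no cochain $h+\delta b$ of $L$ has smaller support than $h$. Define a cochain $\tilde b$ of $K$ by $\tilde b(\rho,S)=(-1)^jb(S)$, and let it vanish on all other faces. Every face in the support of $\delta\tilde b$ contains $\rho$. So adding $\delta\tilde b$ to $f$ replaces $h$ by $h+\delta b$ and changes no other value on a face with at most $j$ vertices outside $T$. The claim follows from the choice of $f$.

Extend $h$ by zero to all $t$-subsets of $T$, and take its coboundary in the full simplex on $T$. For $v\in T$ we have
\[(\delta h)(v,S)=h(S)-(\delta h_v)(S),\]
where $h_v=h(v,\cdot)$, and the last term is absent if $t=0$. By the claim, the left side is non-zero for at least $|\supp h|$ faces $S\in L$. Writing $\mu(\tau)=|\{v\in\tau:\tau-v\in L\}|$ and summing over $v$, we get
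\[|T|\,|\supp h|\leq\sum_{\tau\in\supp\delta h}\mu(\tau).\]
Every $\tau\in\supp\delta h$ is a non-face of $L$ which contains a member of $\supp h$. Therefore some $S\in\supp h$ satisfies
\begin{equation}\label{count}
|T|\leq\sum_{v\in T:\;S+v\notin L}\mu(S+v).
\end{equation}

Each $v$ in this sum lies on the hyperplane spanned by some $d$-subset $Z$ of the face $\rho\cup S$. If $|Z\cap T|=i$, this hyperplane contains at most $d-i$ points of $T\setminus S$. For each such point $v$ we have $\mu(S+v)\leq i+1$, because the removed point must belong to the dependent set $Z+v$. Thus each $Z$ accounts for at most $(d-i)(i+1)\leq c$ in \eqref{count}. This gives $|T|\leq c\binom ud\leq c\binom{k+1}d$, a contradiction.
\end{proof}

\section{Concluding remarks}\label{remarks}

Let $M$ be a loopless matroid of rank $d+1$. As in \cite{HMM}, call a set \emph{uniform} if all its subsets of size at most $d+1$ are independent. The proofs of our geometric upper bounds use only independence and closure. They therefore hold for the complex of uniform sets of $M$, with affine flats of dimension $r-1$ replaced by flats of rank $r$. In particular we have the following.

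\begin{theorem}
Let $X_1,\dots,X_m$ be subsets of a loopless matroid of rank $d+1$. If $X_I$ contains a uniform set of size $A_d(|I|)$ for every non-empty $I\subset[m]$, then there are distinct elements $x_i\in X_i$ which form a uniform set.
\end{theorem}

Holmsen, Mart\'inez-Sandoval and Montejano expected that the analogue $h_{d+1}(k)$ of $g_d(k)$ for arbitrary matroids would behave differently from $g_d(k)$, and that orientability would affect the connectivity. For real homology there is no such difference, since the extremal examples of Remark \ref{sharp} lie in $\R^d$. In rank three there is none for homotopy groups either: $h_3(k)=g_2(k)=k^2+k+1$ for all $k\geq2$.

Three questions are left open. For $d\geq3$, the bounds in Theorem \ref{homotopy} differ by a factor of about $(d+1)^2/(4d)$, and any excess of $g_d(k)$ over the lower bound must come from torsion. When $s-1$ does not divide $\Delta$, our bounds on $p(\Delta,s)$ sometimes differ by $1$. Finally, the infimum of the exponents $\gamma$ for which some function in $O(k^\gamma)$ is admissible in $\R^d$ lies between $d/8$ and $d$, and we do not know its value.

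\end{document}
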